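\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\T{\mathbb{T}}
\def\F{\mathcal{F}}
\def\N{\mathcal{N}}
\def\LL{\mathcal{L}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\essinf}{essinf}

\begin{document}
\title{Generic Existence Results for Systems of Quadratic BSDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study systems of $n$ backward stochastic differential equations (BSDEs
for short), driven by a $d$-dimensional Brownian motion, whose generator is
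a quadratic map $Q(z)$ plus a bounded Lipschitz term. Such a system may have
no solution, even for a bounded terminal condition. We prove that this
failure is exceptional. For every $n$ and every $d\ge2$, and for all $Q$
outside an explicit closed set of codimension at least two, the system has a
bounded solution for every bounded terminal condition. No smallness, Markov
property or a priori bound is assumed. The only hypothesis is a rank
condition of Kalman type. In particular, the counterexample of Frei and dos
Reis disappears under an arbitrarily small change of its coefficients when
$d\ge2$. For $d=1$ it persists on an open set.
\end{abstract}

\noindent\textbf{Key Words:} Multidimensional BSDE; quadratic growth; rank
condition; invariant half-space; BMO martingale.

\medskip
\noindent\textbf{AMS Classification:} 60H10, 60H20, 93B05.

\section{Introduction}

Since the work of Pardoux and Peng \cite{PP} on Lipschitz generators, a basic
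question of the theory has been to know for which data the equation
\[
Y_t=\xi+\int_t^Tf(s,Y_s,Z_s)\,ds-\int_t^TZ_s\,dB_s,\qquad 0\le t\le T,
\]
has an adapted solution $(Y,Z)$ with values in $\R^n\times\R^{n\times d}$.
For $n=1$, quadratic growth in $z$ is no obstacle. Kobylanski \cite{K}
treated bounded terminal conditions, and Briand and Hu \cite{BH} unbounded
ones. Essaky and Hassani \cite{EH} allowed a stochastic quadratic growth,
with or without reflection, by reducing existence to the solvability of one
dominating equation.

These arguments use the order of the real line. The case $n\ge2$, which
arises in stochastic games and in equilibrium theory, is one of the open
problems of Peng \cite{P99}. Frei and dos Reis \cite{FR} showed that a system
of two equations, with a purely quadratic generator and a bounded terminal
condition, can have no solution. Existence is known under each of the
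following kinds of hypotheses:

\medskip
$\bullet$ The terminal condition, an a priori BMO bound or the interaction
is small (see Tevzadze \cite{T}; Harter and Richou \cite{HR}; Horst, Schmidek
and Zhang \cite{HSZ}).

$\bullet$ The data are Markovian, and there are an a priori bound and a
Lyapunov function (see Bensoussan and Frehse \cite{BF}; Xing and
\v{Z}itkovi\'c \cite{XZ}).

$\bullet$ The generator has a projectable, diagonal, triangular or related
structure (see Cheridito and Nam \cite{CN}; Hu and Tang \cite{HT}; Jackson
and \v{Z}itkovi\'c \cite{JZ}; Fan, Hu and Tang \cite{FHT1,FHT2}).

$\bullet$ $n=2$, $d=1$ and $f^i=z^i(z^1+z^2)-\frac12\alpha_i(z^i)^2$, so
that each component obeys a maximum principle (see Wang \cite{W}).

\medskip
For large data, all these results ask for a special form of the generator,
and they say nothing about a quadratic map chosen at random. The main purpose
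of this work is to settle that case. We consider
\begin{equation}\label{bsde}
Y_t=\xi+\int_t^T\big(Q(Z_s)+g(s,Y_s,Z_s)\big)ds-\int_t^TZ_s\,dB_s,
\end{equation}
where the components of $Q:\R^{n\times d}\to\R^n$ are quadratic forms and $g$
is bounded and Lipschitz. We prove the following.

\medskip
\emph{If $d\ge2$, then for every $Q$ in an explicit open dense set of full
measure, Equation (\ref{bsde}) has a solution with $Y$ bounded and $Z$ in
BMO, whatever the horizon $T$, the term $g$ and the bounded terminal
condition $\xi$.}

\medskip
As a particular case, for $n=d=2$ the generator
\begin{equation}\label{fr}
Q(z)=\big(\eps z_{21}z_{22},\ |z|^2\big)
\end{equation}
gives a solution for every bounded $\xi$ if and only if $\eps\ne0$. Up to
scaling, $\eps=0$ is the generator of \cite{FR}.

Our second purpose concerns isotropic generators, whose components are
combinations of the products $z^j\cdot z^k$ of the rows of $z$. They belong
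to the exceptional set when $n\ge2$, and for $d=1$ all quadratic generators
are of this type. We show that an isotropic generator with Gaussian
coefficients gives a solution for all bounded $\xi$, with probability tending
to one as $n\to\infty$. We also show that generic existence is false for
$n=2$, $d=1$. We do not classify the remaining exceptional generators, and we
do not let $Q$ depend on $(t,\omega,y)$.

The proof rests on a dichotomy. If the half-spaces preserved by the equation
enclose a bounded region, we construct a Lyapunov function and then a
solution. If they do not, we read (\ref{bsde}) forward in time as a control
system, as in Peng \cite{P94}. The lack of invariant half-spaces then becomes
useful: it lets us get rid of any surplus lying in a certain cone, in an
arbitrarily short time. This cone takes the place of the order of $\R$, and
existence follows from a single scalar dominating equation, in the spirit of
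\cite{EH}. In this second case the solution is never unique.

The paper is organized as follows. Section 2 fixes the notation and Section 3
states the general results. Sections 4 and 5 treat the two sides of the
dichotomy. Section 6 gives consequences and examples.

\section{Notations}

Let $B$ be a $d$-dimensional Brownian motion on $(\Omega,\F,P)$ and
$(\F_t)_{t\le T}$ its augmented filtration. In this filtration all
martingales are continuous and all stopping times are predictable. We write:

\medskip
$\bullet$ $\E_\tau$ for $\E(\,\cdot\,|\F_\tau)$, and $c,C$ for positive
constants which may change from line to line;

$\bullet$ $|\cdot|$ for Euclidean norms, $v_1,\dots,v_d$ for the canonical
basis of $\R^d$, and $w\otimes v=wv^\top$ for $w\in\R^n$, $v\in\R^d$;

$\bullet$ BMO for the space of progressive processes $Z$ such that
$\E_\tau\int_\tau^T|Z_s|^2ds$ is bounded, uniformly in the stopping time
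$\tau$.

\medskip\noindent
The following assumptions are in force throughout:

\medskip
$\bullet$ $\xi$ is a bounded $\F_T$-measurable random vector in $\R^n$.

$\bullet$ $Q(z)=Q(z,z)$, where $Q(\cdot,\cdot)$ is a symmetric bilinear map
on $\R^{n\times d}$ with values in $\R^n$. We fix $q\ge1$ such that
$|Q(z,z')|\le q|z||z'|$.

$\bullet$ $g(t,\omega,y,z)$ is progressive, uniformly Lipschitz in $(y,z)$,
and $|g|\le b$.

\begin{definition}
A \emph{solution} is a pair $(Y,Z)$ satisfying (\ref{bsde}), with $Y$
continuous, adapted and bounded, and $Z\in\mathrm{BMO}$. A \emph{trajectory}
is a solution of the forward equation
\[
dY_t=-\big(Q(Z_t)+g(t,Y_t,Z_t)\big)dt+Z_t\,dB_t,
\]
where the \emph{control} $Z$ is progressive and $\int_0^T|Z_t|^2dt<\infty$
a.s.
\end{definition}

A trajectory is determined by its starting time, its starting point and its
control. By Gronwall's lemma, two trajectories with the same control satisfy
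\begin{equation}\label{gron}
|Y_t-Y'_t|\le C|Y_\sigma-Y'_\sigma|,\qquad t\ge\sigma .
\end{equation}
For a smooth function $\varphi$ on $\R^n$ we put
\[
\LL\varphi(y,z)=\tfrac12\tr\big(z^\top D^2\varphi(y)z\big)-D\varphi(y)\cdot Q(z).
\]
When $g=0$, this is the drift of $\varphi(Y)$, and $D\varphi(y)z\in\R^d$ is
its diffusion coefficient. Finally, let
\begin{align*}
\N&=\{\nu\in\R^n:\ |\nu|=1,\ \ \nu\cdot Q(z)\le0\text{ whenever }\nu^\top z=0\},\\
\N^\circ&=\{y\in\R^n:\ \nu\cdot y\le0\text{ for all }\nu\in\N\}.
\end{align*}
The set $\N$ is compact. Comparing $z$ with $z-\nu\nu^\top z$ gives
\begin{equation}\label{half}
\nu\cdot Q(z)\le2q|\nu^\top z||z|,\qquad\nu\in\N .
\end{equation}
We think of $\N$ as the set of outer normals of the invariant half-spaces.

\section{General existence results}

We use the following three conditions on $Q$.

\medskip\noindent
\textbf{(H.1)} If $V$ is a subspace of $\R^n$ containing a vector $e\ne0$,
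and if
\[
Q(e\otimes v,\,w\otimes v')\in V\qquad\text{for all }w\in V,\ v,v'\in\R^d,
\]
then $V=\R^n$.

\noindent\textbf{(H.2)} $\N=\emptyset$.

\noindent\textbf{(H.3)} $\N^\circ=\{0\}$.

\medskip
Condition (H.1) is a rank condition of Kalman type. It says that each
$e\ne0$ is a cyclic vector for the $d^2$ linear maps
$w\mapsto Q(e\otimes v_k,w\otimes v_l)$.

\begin{theorem}\label{main}
Suppose that one of (H.1), (H.2), (H.3) holds. Then Equation (\ref{bsde}) has
a solution. If moreover $\N^\circ\ne\{0\}$, the set of initial values $Y_0$
of solutions has nonempty interior.
\end{theorem}

The case $\N^\circ\ne\{0\}$ is proved in Section 4, and the case
$\N^\circ=\{0\}$ in Section 5. The announced result follows at once.

\begin{theorem}\label{generic}
Let $n\ge1$ and $d\ge2$. The quadratic maps which violate (H.1) form a closed
semialgebraic set of codimension at least two. For every other $Q$, Equation
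(\ref{bsde}) has a solution for all $T$, $g$ and $\xi$.
\end{theorem}

\begin{proof}
Fix $1\le k\le n-1$. The flags $\R e\subset V$ with $\dim V=k$ form a compact
real algebraic manifold of dimension $k(n-k)+k-1$. A given flag violates
(H.1) when $Q(\cdot,\cdot)$, taken modulo $V$, vanishes on
$(e\otimes\R^d)\times(V\otimes\R^d)$. This amounts to
\[
(n-k)\Big(\frac{d(d+1)}2+(k-1)d^2\Big)\ge(n-k)(4k-1)
\]
independent linear conditions on $Q$. The union of these subspaces over all
such flags is closed and semialgebraic, and its codimension is at least
$(n-k)(3k-1)-(k-1)\ge2k$. Now apply Theorem \ref{main}.
\end{proof}

\section{Existence without a maximum principle}

In this section $\N^\circ\ne\{0\}$, and (H.1) or (H.2) holds. Note that
$n\ge2$, since $\N=\{\pm1\}$ when $n=1$.

\subsection{Choice of an axis}

Put $\overline Q(y)=\sum_kQ(y\otimes v_k)$.

\begin{lemma}\label{axis}
There is a unit vector $e$ such that $\overline Q(e)\in\R e$ and
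$\nu\cdot e<0$ for all $\nu\in\N$.
\end{lemma}

\begin{proof}
Let $S$ be the set of unit vectors of $\N^\circ$. If $\nu\in\N$ and
$\nu\cdot y=0$, then $\nu\cdot\overline Q(y)\le0$. We first find $e\in S$
with $\overline Q(e)\in\R e$.

If $\N^\circ$ is a subspace, $\overline Q$ maps it into itself. Either
$\overline Q$ vanishes at a point of $S$, or $\overline Q/|\overline Q|$ is
an even map of the sphere $S$ into itself. Such a map has a fixed point: this
is obvious if $S$ has two points, and otherwise its degree is even, so that
it is not homotopic to the antipodal map.

If $\N^\circ$ is not a subspace, take $u\in S$ with $-u\notin S$. Let
$F:S\to S$ be continuous. The vector $|y|F(y/|y|)+(1-|y|)u$ does not vanish
on $\N^\circ\cap\{|y|\le1\}$. Brouwer's theorem, applied to its
normalization, gives a fixed point of $F$. The flow of the tangent field
$\overline Q(y)-(y\cdot\overline Q(y))y$ preserves each hemisphere
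$\{\nu\cdot y\le0\}$, $\nu\in\N$, and hence preserves $S$. Fixed points of
its time-$t$ maps accumulate, as $t\downarrow0$, at a zero $e$ of the field.

Suppose now that $\nu\cdot e=0$ for some $\nu\in\N$, and let $V=\nu^\perp$.
The form $\nu\cdot Q$ is negative semidefinite on $V\otimes\R^d$, and
$\sum_k\nu\cdot Q(e\otimes v_k)=0$. So $e\otimes\R^d$ lies in its kernel,
which contradicts (H.1). Under (H.2) there is nothing to prove.
\end{proof}

From now on we write $y=se+x$ with $x\perp e$, and we denote by $\pi$ the
orthogonal projection on $e^\perp$. The quadratic map
$a(v)=\pi Q(e\otimes v)$ has trace zero:
\begin{equation}\label{trace}
\text{the sum of $a(v)$ over any orthonormal basis of $\R^d$ vanishes.}
\end{equation}

\subsection{The forward control system}

Let $\widetilde B$ be a $d$-dimensional Brownian motion on $[0,\infty)$, in
an arbitrary filtration. A \emph{move} is a solution of
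\[
dy_u=-Q(z_u)\,du+z_u\,d\widetilde B_u,
\]
run up to an a.s.\ finite stopping time. Its \emph{cost} is $\int|z_u|^2du$.
Moves can be translated and concatenated. Their starting points may be
random, and all the bounds below are deterministic.

\begin{lemma}\label{descent}
Let $\Phi$ be smooth and $G$ continuous on an open set $O$, and suppose that
$\Sigma=\{y\in O:\Phi\le\ell,\ G\ge0\}$ is compact. Assume that for each
$y\in\Sigma$ we have $D\Phi(y)\ne0$, and that there is $z$ with
\[
D\Phi(y)z=0,\qquad\LL\Phi(y,z)<0 .
\]
Then every point of $\Sigma$ can be moved to $\{G=0\}$, inside $\Sigma$ and
at bounded cost.
\end{lemma}

\begin{proof}
Given $(y,z)$ as above, project the columns of $z$ on $D\Phi(y')^\perp$. For
$y'$ near $y$, this defines a smooth feedback $z(y')$ with the same two
properties. By compactness there are $r,c>0$ and finitely many bounded
Lipschitz feedbacks such that, on each ball of radius $r$ centered in
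$\Sigma$, one of them satisfies $D\Phi\,z=0$ and $\LL\Phi\le-c$. Use it until
the process leaves the ball, then choose again, and stop when $G=0$. The
switching times do not accumulate, because the coefficients are bounded. We
have $d\Phi(y_u)\le-c\,du$, with no martingale part. So the process stays in
$\Sigma$ and stops before time $(\ell-\min_\Sigma\Phi)/c$.
\end{proof}

The rank condition allows us to approach the axis with certainty, while
keeping the axial displacement bounded.

\begin{lemma}\label{steer}
Assume (H.1). For each $R_0$ there is $C_0$ with the following property. For
every $r>0$, each point with $|x|\le R_0$ can be moved into $\{|x|\le r\}$,
staying within distance $C_0$ of the starting point. The cost is bounded by a
constant depending on $R_0$ and $r$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $W_0=\R e$, and let $W_{k+1}$ be spanned by $W_k$ and the
vectors $Q(e\otimes v,w\otimes v')$, $w\in W_k$. By (H.1), $W_{n-1}=\R^n$.
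For $k\ge1$ let $\pi_k$ be the orthogonal projection on
$V_k=W_k\cap W_{k-1}^\perp$. For a matrix $\zeta$ with columns in $e^\perp$,
set
\[
J(v,\zeta)=\sum_{k\ge1}\pi_{k+1}Q(e\otimes v,\pi_k\zeta).
\]
The values of $a$ span $V_1$, and those of $J$ span $\bigoplus_{k\ge2}V_k$.
For $p\in e^\perp\setminus\{0\}$ define the continuous function
\[
\chi(p,v)=\max_{\zeta:\ p^\top\zeta=0}\big(4p\cdot J(v,\zeta)-|\zeta|^2\big)\ge0 .
\]
We claim that there is a unit vector $v$ with $p\cdot a(v)>0$ or
$\chi(p,v)>0$. Suppose not. By (\ref{trace}), $p\cdot a\equiv0$, so
$p\perp V_1$. Also, for all $v,v'$, the linear form
$w\mapsto p\cdot J(v,w\otimes v')$ on $e^\perp$ vanishes on $p^\perp$. Thus
$p$ is an eigenvector of the transpose of $w\mapsto J(v,w\otimes v')$. This
map is nilpotent, so $p\cdot J\equiv0$. Hence $p=0$, a contradiction.

By compactness, there is $c>0$ such that for all $\frac12\le|p|\le1$ and all
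$\lambda\ge1$,
\begin{equation}\label{gain}
\max_{|v|=1}\big(2\lambda\,p\cdot a(v)+\chi(p,v)\big)\ge c .
\end{equation}
Indeed, this is clear if some $p\cdot a(v)$ is bounded away from zero. If
instead some $\chi(p,v)$ is, average over an orthonormal basis containing $v$
and use (\ref{trace}).

\emph{Step 2.} For $0<\eps<1$ let $\Delta$ act on $V_k$ as multiplication by
$\eps^{n+k}$. Put $\|x\|_\eps=|\Delta^{-1}x|$. We check the hypothesis of
Lemma \ref{descent} for
\[
\Phi=s^2/\eps+\|x\|_\eps^2,\qquad G=\|x\|_\eps-\tfrac12,\qquad\ell=1 .
\]
On $\Sigma$ we have $|s|\le\sqrt\eps$, and $p=\Delta^{-1}x$ satisfies
$\frac12\le|p|\le1$. Choose $v$ by (\ref{gain}) with $\lambda=\eps^{1-n}$,
and let $\zeta_0$ be the maximizer in $\chi(p,v)$, which is bounded. Set
\[
\zeta=\zeta_0-s|p|^{-2}\,p\otimes v,\qquad z=\eps\,e\otimes v+\Delta\zeta .
\]
Then $D\Phi\,z=2(sv^\top+p^\top\zeta)=0$ and $Q(z)=O(\eps^2)$. Since
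$Q(e\otimes v,\pi_k\zeta)\in W_{k+1}$,
\[
\Delta^{-1}\pi Q(z)=\eps^{1-n}a(v)+2J(v,\zeta)+O(\eps).
\]
Therefore, uniformly on $\Sigma$,
\[
\LL\Phi=\eps+|\zeta|^2-\frac{2s}\eps\,e\cdot Q(z)-2p\cdot\Delta^{-1}\pi Q(z)
\le-c+O(\sqrt\eps).
\]
So for all $\eps\le\eps_0$, any point with $\|x\|_\eps\le1$ can be moved into
$\{\|x\|_\eps\le\frac12\}$. During this move $\|x\|_\eps\le1$, and $s$ stays
within $\sqrt\eps$ of its initial value.

\emph{Step 3.} If $\|x\|_{\eps_0}>1$, apply Step 2 around the center
$(1-\|x\|_{\eps_0}^{-1})x$. This lowers $\|x\|_{\eps_0}$ by at least
$\frac12$. After a number of such moves depending only on $R_0$, we have
$\|x\|_{\eps_0}\le1$. Then apply Step 2 with $\eps_j=2^{-j/(2n)}\eps_0$, for
$j=0,1,\dots$, until $\eps_j\le r$. This is possible because
$\|x\|_{\eps_{j+1}}\le2\|x\|_{\eps_j}$. Since $\sum_j\sqrt{\eps_j}<\infty$,
the displacement is bounded independently of $r$.
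\end{proof}

The next lemma uses the absence of invariant half-spaces to go down the axis.

\begin{lemma}\label{return}
There are $L\ge2$ and $r_0>0$ such that, for every $r\in(0,1]$, each point
with $s=L$ and $|x|\le r_0$ can be moved into
$\{1\le s\le L-1,\ |x|\le r\}$. The move is bounded, and so is the
conditional expectation of its remaining cost at any stopping time. The
bounds may depend on $r$.
\end{lemma}

\begin{proof}
Assume (H.1). By Lemma \ref{axis} there is $\Lambda\ge1$ such that
$\nu\cdot y<0$ for all $\nu\in\N$ and all $y\ne0$ in the cone
$\Gamma=\{\Lambda|x|\le s\}$. On the interior of $\Gamma$ put
\[
F=\Lambda^2|x|^2/s^2,\qquad\Phi=\ln s-\ln(1-F).
\]
The field $N=(1-F)D\Phi=(1-F)e/s+DF$ is homogeneous of degree $-1$. It is
continuous and nonzero on $\Gamma\setminus\{0\}$, and $N\cdot y=1-F\ge0$.
Hence $N/|N|\notin\N$. By compactness of $\Gamma\cap\{s=1\}$, at each point
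there is a unit matrix $z$ with $N^\top z=0$ and $N\cdot Q(z)\ge c/s$. For
this $z$ we have $DF\,z/(1-F)=-e^\top z/s$. So the first order terms in
$D^2\Phi$ cancel, and
\[
(1-F)\,\LL\Phi=\tfrac12\tr(z^\top D^2F\,z)-N\cdot Q(z)\le C/s^2-c/s .
\]
This is negative for $s\ge R_0$, with some $R_0\ge1$. Thus Lemma
\ref{descent} applies, with $G=s-R_0$ and any $\ell$.

Take $C_0$ from Lemma \ref{steer}, $L=R_0+2C_0+1$ and $r_0=1/(2\Lambda)$.
Translate $\Gamma$ so that its vertex is $C_0e$. We can then move to a point
with $s=C_0+R_0$ and $|x|\le R_0$. Lemma \ref{steer} completes the move.

Assume (H.2). For every unit vector $\nu$ there is a unit matrix $z$ with
$\nu^\top z=0$ and $\nu\cdot Q(z)\ge c$. So Lemma \ref{descent} applies to
$\Phi=|y|^2$ and $G=|y|-R_0$, for some $R_0\ge5$. Take $L=4$ and $r_0=1$.
From a point $y_0$ with $|y_0|\le R_0$, use the control $(2e-y_0)\otimes v_1$
until $|\widetilde B^1|=1$ or until time $r/(q(R_0+2)^2)$. With a fixed
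positive probability $\widetilde B^1$ reaches $1$, and then $|y-2e|\le r$.
Otherwise, go back to the ball of radius $R_0$ and try again. Each attempt is
bounded and has bounded cost, and the number of attempts is geometric.
\end{proof}

Let $\mu=10q+4$ and $h(s)=\exp(\mu s)-1$. Fix $\kappa>0$ with
$\kappa h'(L)\le\min(1,r_0)$, and put
\[
H=\{s\ge0,\ |x|\le\kappa h(s)\},\qquad H_0=\{|x|\le\kappa s\}.
\]
Since $h'\ge1$, we have $H+H_0\subset H$. A surplus lying in $H$ can be
removed, in the following sense.

\begin{proposition}\label{dispose}
There is $C$ such that, for $0<r\le s_0\le1$, each point of $H\cap\{s=s_0\}$
can be moved to $H\cap\{s=r\}$. The move stays in $\{|y|\le C\}$, and its
expected cost is at most $Cs_0$. The conditional expectation of its remaining
cost at any stopping time is at most $C$.
\end{proposition}

\begin{proof}
Put $\theta=x/h(s)$. While $r<s<L$, use the control
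$z=(e+h'(s)\theta)\otimes v$, with $v\in\{v_1,\dots,v_d\}$. By It\^o's
formula $\theta$ has no martingale part, and
\[
h\,\dot\theta=-\pi Q(z)+h'\,(e\cdot Q(z))\,\theta-\tfrac12h''\theta .
\]
If $|\theta|\le\kappa$, then $|z|^2\le2$ and
$|\pi Q(z)-a(v)|\le3qh'|\theta|$. Hence
\[
h\,\theta\cdot\dot\theta\le-\theta\cdot a(v)+(5q-\mu/2)h'|\theta|^2
\le-\theta\cdot a(v)-2|\theta|^2 .
\]
By (\ref{trace}) we can choose $v$ with $\theta\cdot a(v)\ge0$. We renew this
choice whenever $\theta$ has moved by $\kappa^2/q$. These times do not
accumulate, since $\dot\theta$ is bounded for $r\le s\le L$. Then
$-\theta\cdot a(v)\le\kappa^2$ at all times, so $\theta\cdot\dot\theta<0$
when $|\theta|=\kappa$. Thus the process stays in $H$.

The coordinate $s$ is a Brownian motion with a drift bounded by $2q$. For
$\phi(s)=1-\exp(-(4q+2)s)$, the drift of $\phi(s)$ is at most $-c$ on
$[0,L]$. So the exit time from $(r,L)$ has expectation at most
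$\phi(s_0)/c$, and the exit is at $L$ with probability at most
$\phi(s_0)/\phi(L)$.

In that event, use Lemma \ref{return} with accuracy $\kappa$ to reach
$H\cap\{1\le s\le L-1\}$, and start again. Each new attempt fails with
conditional probability at most $\phi(L-1)/\phi(L)<1$. The bounds follow, as
$\phi(s_0)\le Cs_0$.
\end{proof}

\subsection{A dominating process}

The next lemma is a probabilistic relative of the extension theorem of
Varopoulos \cite{V}.

\begin{lemma}\label{fv}
For each $\lambda>0$ there is a bounded continuous adapted process $A$ of
finite variation such that $A_T=\xi$ and $\E_t\exp(\lambda\int_t^T|dA|)$ is
bounded.
\end{lemma}

\begin{proof}
Let $M_t=\E_t\xi$ and $\ell=2\|\xi\|_\infty+1$, and put
$\delta=\frac12\exp(-\lambda\ell)$. Start with $\sigma=0$ and $A_0=0$.

Suppose that $A$ is built up to a stopping time $\sigma$, with
$|A_\sigma|\le\|\xi\|_\infty$. On $\{\sigma<T\}$ choose $\F_\sigma$-measurable
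times $\sigma<t_1<t_2<\dots\uparrow T$ such that
$S=\sum_j|M_{t_{j+1}}-M_{t_j}|$ satisfies $\E_\sigma S\le\delta$. Consider the
piecewise linear adapted process which equals $A_\sigma$ on $[\sigma,t_1]$
and $M_{t_j}$ at time $t_{j+1}$. It tends to $\xi$ at $T$. Let $A$ follow it
until
\[
\sigma'=\inf\{t\ge\sigma:\E_tS\ge1\}\wedge T,
\]
and start again at $\sigma'$ if $\sigma'<T$.

The variation accumulated between $t_2$ and $\sigma'$ is
$\F_{\sigma'}$-measurable and at most $S$. It is therefore at most
$\E_{\sigma'}S\le1$. So each stage contributes at most $\ell$ to the
variation. By Doob's inequality, $P(\sigma'<T|\F_\sigma)\le\delta$. Thus
there are finitely many stages, and the exponential moment is bounded by a
geometric series.
\end{proof}

Let $\gamma=4q/\kappa$, take $A$ from Lemma \ref{fv} with
$\lambda=\gamma^2$, and set
\[
U_t=\frac1\gamma\ln\E_t\exp\Big(\gamma^2\int_t^T|dA|\Big)+\gamma b(T-t),
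\qquad X=A+Ue .
\]
The process $X$ is bounded and continuous, and $X_T=\xi$. For some $\rho$,
the process $U$ solves the scalar quadratic BSDE
\[
dU=-\gamma|dA|-\gamma b\,dt-\frac\gamma2|\rho|^2dt+\rho\cdot dB,\qquad U_T=0 .
\]
Put $dI=2\gamma(|dA|+b\,dt+|\rho|^2dt)$. Since $U$ is bounded,
$\E_\tau(I_T-I_\tau)\le C$.

If a trajectory $Y$ uses the control $e\otimes\rho$, its \emph{surplus}
$W=Y-X$ satisfies
\begin{equation}\label{surplus}
dW=\big(\gamma e|dA|-dA\big)+(\gamma be-g)\,dt
+\Big(\frac\gamma2|\rho|^2e-Q(e\otimes\rho)\Big)dt .
\end{equation}
By the choice of $\gamma$, each of the three terms lies in the cone $H_0$.
Moreover $e\cdot dW\le dI$.

\subsection{Proof of Theorem \ref{main} when $\N^\circ\ne\{0\}$}

We follow $X$ and remove the surplus from time to time. The removals use an
accelerated clock, a device which goes back to Dudley \cite{D}.

Let $r_j=2^{-j-3}$. We construct a trajectory and stopping times
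$0=\tau_0\le\tau_1\le\dots<T$ such that
\begin{equation}\label{inv}
W_{\tau_j}\in r_je+H,\qquad e\cdot W_{\tau_j}\le6r_j .
\end{equation}
For $Y_0$ we take any point such that (\ref{inv}) holds with $j=0$. These
points form a set with nonempty interior.

From $\tau_j$ on, use the control $e\otimes\rho$ until the first time
$\sigma_j$ at which $e\cdot W=1$ or $t=(\tau_j+T)/2$. By (\ref{surplus}), $W$
remains in $r_je+H$. Write $\sigma=\sigma_j$. Let $\sigma'$ be the first time
at which the continuous process
\[
\frac4{\kappa r_j}\big(|X_t-X_\sigma|+b(t-\sigma)\big)+\frac{2(t-\sigma)}{T-\sigma},
\qquad t\ge\sigma,
\]
reaches $1$. Then $\sigma<\sigma'<T$. Let $\sigma'_l$, $l\ge0$, be the first
time at which it reaches $1-2^{-l}$. Choose constants $\lambda_l>0$ with
$P(\lambda_l^2(\sigma'_{l+1}-\sigma'_l)<1)\le2^{-l}$, and put
$\lambda(t)=\lambda_l$ on $(\sigma'_l,\sigma'_{l+1}]$. By the Borel--Cantelli
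lemma, $u(t)=\int_\sigma^t\lambda^2$ maps $[\sigma,\sigma')$ onto
$[0,\infty)$. By L\'evy's theorem,
$\widetilde B_{u(t)}=\int_\sigma^t\lambda\,dB$ defines a Brownian motion in
the time-changed filtration.

Let $(y,z)$ be the move of Proposition \ref{dispose} from $W_\sigma-r_je$ to
$H\cap\{s=r_j\}$. If $s\le r_j$ already, we take the empty move. Use the
control $Z_t=\lambda(t)z_{u(t)}$ until the move is over. This happens at a
time $\tau_{j+1}<\sigma'$. Since $Q$ is homogeneous of degree two, on
$[\sigma,\tau_{j+1}]$ we have
\[
W_t=r_je+y_{u(t)}+\delta_t,\qquad
\delta_t=X_\sigma-X_t-\int_\sigma^tg\,ds,\qquad|\delta_t|\le\kappa r_j/4 .
\]
As $\frac12r_je+\delta_t\in H_0$, property (\ref{inv}) holds for $j+1$.

On each interval $[\tau_j,\sigma_j]$, either the remaining time is halved or
$I$ increases by at least $\frac14$. Hence $\tau_j\uparrow T$. By
construction $W$ is bounded on $[0,T)$, and therefore so is $Y$.

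The time change preserves costs. Given $\F_{\sigma_j}$, the $j$th move has
expected cost at most $C(6r_j+I_{\sigma_j}-I_{\tau_j})$. Let $\tau$ be a
stopping time. The move belonging to the interval $[\tau_j,\tau_{j+1})$ which
contains $\tau$ has expected remaining cost at most $C$. Therefore
\[
\E_\tau\int_\tau^T|Z_t|^2dt\le C+C\sum_jr_j+C\,\E_\tau(I_T-I_\tau)\le C .
\]
So $Z\in\mathrm{BMO}$, and $Y$ extends continuously to $T$. By (\ref{inv}),
$W_{\tau_j}\to0$, that is, $Y_T=X_T=\xi$. \qed

\section{Existence under a maximum principle}

In this section $\N^\circ=\{0\}$. By compactness there are
$\nu_1,\dots,\nu_m\in\N$ with $\max_i\nu_i\cdot y\ge c|y|$ for all $y$. We
number them so that $\nu_1,\dots,\nu_n$ are linearly independent. Put
\[
D_t=\{y:\ \max_i\nu_i\cdot y\le\|\xi\|_\infty+1+b(T-t)\},\qquad
R=\max_{D_0}|y|+bT+2 .
\]

\subsection{A Lyapunov function and approximate solutions}

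For $\theta\in[0,1]$, let $\LL_\theta$ be the operator $\LL$ with $\theta Q$
in place of $Q$.

\begin{lemma}\label{lyap}
There is a smooth function $\psi\ge0$ such that, for $|y|\le2R$ and all
$z,\theta$,
\[
|y|^2\le\psi(y)\le C|y|^2,\qquad\LL_\theta\psi(y,z)\ge|z|^2 .
\]
\end{lemma}

\begin{proof}
All statements are for $|y|\le2R$ and $\theta\in[0,1]$. Call $\varphi$
\emph{good} on a subspace $\mathcal Z$ of $\R^{n\times d}$ if
$\LL_\theta\varphi>0$ for $z\in\mathcal Z\setminus\{0\}$. We use the identity
\begin{equation}\label{exp}
\LL_\theta e^{\lambda u}=\lambda e^{\lambda u}
\big(\LL_\theta u+\tfrac\lambda2|Du\,z|^2\big).
\end{equation}

Let $\nu\in\N$, and let $\varphi$ be good on
$\mathcal Z\cap\{\nu^\top z=0\}$. Replacing $\varphi$ by $e^{\lambda\varphi}$,
we may assume that $\LL_\theta\varphi>2q|D\varphi\,z|$ for unit $z$ in this
subspace. By compactness, the same holds for unit $z\in\mathcal Z$ with
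$|\nu^\top z|$ small. Let $u=\nu\cdot y+\eps(\varphi-\varphi(0))$ with $\eps$
small. If $z\in\mathcal Z$ is a unit matrix and $Du\,z=0$, then
$|\nu^\top z|=\eps|D\varphi\,z|$. By (\ref{half}),
\[
\LL_\theta u\ge\eps\big(\LL_\theta\varphi-2q|D\varphi\,z|\big)>0 .
\]
By (\ref{exp}) and compactness, $e^{\lambda u}$ is good on $\mathcal Z$ for
all large $\lambda$.

Apply this successively to the subspaces $\{z:\nu_i^\top z=0,\ i\le k\}$,
starting from $k=n$, where the subspace is $\{0\}$. We obtain a function
which is good on $\R^{n\times d}$. Apply the construction once more to this
function and to each $\nu_i$, $i\le m$. We get functions $u_i$ with
$u_i(0)=0$ such that $e^{\lambda u_i}$ is good on $\R^{n\times d}$ for large
$\lambda$. If $\eps$ is small, then $\max_iu_i\ge c|y|$, and
$\sum_ic_iDu_i(0)=0$ for some $c_i>0$. The function
$\psi=\sum_ic_i(e^{\lambda u_i}-1)$ is good, vanishes to second order at $0$,
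and satisfies
\[
\psi\ge\lambda\sum_ic_iu_i+\frac{\lambda^2}2\sum_ic_i(u_i^+)^2
\ge(c\lambda^2-C\lambda)|y|^2 .
\]
Take $\lambda$ large, multiply by a constant, and cut off outside the ball.
\end{proof}

By It\^o's formula there is $c_0$ with the following property. For every
trajectory bounded by $R$, all stopping times $\sigma\le\tau$ and every
$\F_\sigma$-measurable $y$ with $|y|\le R$,
\begin{equation}\label{E}
\psi(Y_\sigma-y)+\E_\sigma\int_\sigma^\tau|Z_t|^2dt
\le\E_\sigma\big[\psi(Y_\tau-y)+c_0(\tau-\sigma)\big].
\end{equation}
The approximating trajectories below stay close to $D_0$ with probability
tending to one. We always switch off their control when they reach distance
$1$ from $D_0$. They are then bounded by $R-1$, and (\ref{E}) applies.

Let $\T$ be the set of dyadic multiples of $T$ in $[0,T]$. A stopping time is
\emph{simple} if it takes finitely many values, all in $\T$.

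\begin{lemma}\label{dense}
Let $\beta$ be simple and let $\eta\in D_\beta$ be $\F_\beta$-measurable.
There are trajectories $Y^k$ such that
$|Y^k_\beta-\eta|+\sup_{t\le\beta}\dist(Y^k_t,D_t)\to0$ in probability.
\end{lemma}

\begin{proof}
We use the following case of \cite[Theorems 2.5 and 2.8]{XZ}. Let $G$ be
bounded and Lipschitz. Let $f_k(z)$ be Lipschitz generators which converge
locally uniformly to $f$, with $|f_k|\le C|z|^2$. Suppose that their
solutions $u_k(t,B_t)$ with terminal condition $G(B_T)$ satisfy $|u_k|\le R$.
Suppose also that a $C^2$ function $\psi\ge0$ with $\psi(0)=0$ satisfies
$\frac12\tr(z^\top D^2\psi\,z)-D\psi\cdot f_k(z)\ge|z|^2$ for $|y|\le2R$ and
all $k,z$. Then the BSDE with data $(f,G(B_T))$ has a solution $u(t,B_t)$,
where $u$ is a locally uniform limit of a subsequence of $(u_k)$.

\emph{Step 1: $g=0$ and $\beta=t$ is deterministic.} Take
$f_k=\min(1,k/|z|)Q$ and $G$ with values in $D_t$. By (\ref{half}),
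$\nu_i\cdot f_k\le2qk|\nu_i^\top z|$. So $u_k$ takes values in $D_t$, by
Girsanov's theorem. By Lemma \ref{lyap}, the Markovian equation with
generator $Q$ has a $D_t$-valued solution, on any time interval.

By density we may assume that $\eta$ is a function of
$B_{s_1},\dots,B_{s_l}$, with $s_l=t$. Approximate it by
$\sum_j1_{F_j}G_j(B_{s_l}-B_{s_{l-1}})$, where $(F_j)$ is a finite partition
in $\sigma(B_{s_1},\dots,B_{s_{l-1}})$ and the $G_j$ are Lipschitz and
$D_t$-valued. Solve on $[s_{l-1},s_l]$. The value at $s_{l-1}$ is a
$D_t$-valued function of $B_{s_1},\dots,B_{s_{l-1}}$, so we can repeat. After
$l$ steps, concatenate the controls.

\emph{Step 2: the general case.} Take a dyadic grid $(t_i)$ of mesh $\delta$
containing the values of $\beta$. We define $\eta_i\in D_{t_i}$ backward,
with $\eta_i=\eta$ on $\{\beta=t_i\}$ and $\eta_i=0$ on $\{\beta<t_i\}$. Let
$(y^i,Z^i)$ be given by Step 1 for the target $\eta_{i+1}$, with a very small
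error. On $\{\beta>t_i\}$ put
\[
I_i=\int_{t_i}^{t_{i+1}}g(s,y^i_s,Z^i_s)\,ds,\qquad
\eta_i=\operatorname{proj}_{D_{t_{i+1}}}(y^i_{t_i})+\E_{t_i}I_i .
\]
Let $(y,Z)$ equal $(y^i,Z^i)$ on $(t_i,t_{i+1}]$. On $[0,\beta]$ it satisfies
the integral equation of a trajectory, up to three errors: those of Step 1, a
term $O(\delta)$, and the martingale $\sum_i(I_i-\E_{t_i}I_i)$. The maximum
of the latter is $O(\sqrt\delta)$ in $L^2$. Gronwall's lemma gives the
result.
\end{proof}

\subsection{Tubes}

To pass from approximate to exact solutions, we look for random sets from
which the target remains approximately attainable. Sets of attainable
continuation values, combined with a geometric number of restarts, are also
used by Wang \cite{W} for his two-dimensional system. Our construction of the
sets is different and needs no convexity. For a family $K=(K_t)_{t\in\T}$,
put
\[
d^K_{\alpha,\beta}(Y)=\sup\{\dist(Y_t,K_t):\ t\in\T,\ \alpha\le t\le\beta\}.
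\]
The notation $\eta\in K_\beta$ includes $\F_\beta$-measurability.

\begin{definition}
A \emph{tube} is a family of nonempty $\F_t$-measurable random compact sets
$K_t\subset D_t$, $t\in\T$, with $K_T=\{\xi\}$ and the following property.
For every simple $\beta$ and every $\eta\in K_\beta$, there are trajectories
$Y^k$ such that $|Y^k_\beta-\eta|+d^K_{0,\beta}(Y^k)\to0$ in probability.
\end{definition}

By Lemma \ref{dense}, the choice $K_t=D_t$ for $t<T$ gives a tube. For a tube
$K$ and $y\in D_0$, let
\[
m^y_t=\min_{x\in K_t}\psi(x-y)+c_0t .
\]
Take for $\eta$ a minimizer and pass to the limit in (\ref{E}). This shows
that $m^y$ is a bounded submartingale on $\T$. It is Lipschitz in $y$. So
a.s.\ it has one-sided limits along $\T$ at every $t$, for all $y$ at once.

A compact subset of $D_0$ is the zero set of the corresponding function
$y\mapsto\min_x\psi(x-y)$. Hence $K$ has one-sided limits $K_{t\pm}$ for the
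Hausdorff distance $d_H$. We put $K_{T+}=K_T$. Submartingales of the Brownian
filtration can only jump upward, so
\begin{equation}\label{jumps}
K_{t+}\subset K_{t-}\ \text{ for all }t,\qquad
K_{t+}\subset K_t\subset K_{t-}\ \text{ for }t\in\T .
\end{equation}

\begin{lemma}\label{inter}
The intersection $K$ of a decreasing sequence of tubes $K^j$ is a tube.
\end{lemma}

\begin{proof}
The submartingales $m^{j,y}$ of $K^j$ increase to $m^y$. So $K$ also has
one-sided limits and satisfies (\ref{jumps}). By predictability, for every
stopping time $\tau\le T$ there are simple times $\alpha_l\to\tau$ with
$P(\alpha_l<\tau\text{ or }\alpha_l=0)\to1$.

\emph{Step 1: convergence away from the jumps of $K$.} For $\tau>0$, optional
sampling gives
$\E[m^{j,y}_{\tau-};\alpha_l<\tau]\ge\E[m^{j,y}_{\alpha_l};\alpha_l<\tau]$.
Let $j\to\infty$ and then $l\to\infty$. Since $m^{j,y}\le m^y$, we get
$\lim_jm^{j,y}_{\tau-}=m^y_{\tau-}$ a.s. By the predictable section theorem,
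a.s.\ $\bigcap_jK^j_{t-}=K_{t-}$ for all $t>0$.

Suppose that $t_j\to t>0$, $x_j\in K^j_{t_j}$ and $x_j\to x$. By
(\ref{jumps}), $x\in K^l_{t-}$ for each $l$, so $x\in K_{t-}$. On the other
hand, every limit of the sets $K_{t_j}$ contains $K_{t+}$.

Fix $\eps>0$. Call $t$ \emph{exceptional} if $t=0$ or
$d_H(K_{t-},K_{t+})>\eps$. There are finitely many exceptional times. We list
them as stopping times $0=\tau_0<\tau_1<\cdots$, with $\tau_i=\infty$ after
the last one. By the above, a.s.\ for every compact set $F$ containing no
exceptional time,
\begin{equation}\label{dini}
\limsup_j\ \sup_{t\in F\cap\T}d_H(K^j_t,K_t)\le\eps .
\end{equation}

\emph{Step 2: links.} Let $\alpha\le\beta$ be simple, $\zeta\in K_\alpha$ and
$\eta\in K_\beta$. A \emph{link} from $(\alpha,\zeta)$ to $(\beta,\eta)$ is a
sequence of trajectories $Y^j$ on $[\alpha,\beta]$ such that
\[
|Y^j_\alpha-\zeta|+|Y^j_\beta-\eta|+d^{K^j}_{\alpha,\beta}(Y^j)\to0
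\quad\text{in probability}.
\]
Links can be concatenated, by (\ref{gron}). By (\ref{E}), a link implies
\begin{equation}\label{link}
\psi(\zeta-y)+c_0\alpha\le\E_\alpha[\psi(\eta-y)+c_0\beta],\qquad y\in D_0 .
\end{equation}

Given $\alpha$, $\beta$ and $\eta$, there is a link from $(\alpha,\zeta)$ for
some $\zeta$. Indeed, since $K^j$ is a tube, we can choose $Y^j$ with
$|Y^j_\beta-\eta|+d^{K^j}_{0,\beta}(Y^j)\to0$ a.s. The sequence $Y^j_\alpha$
is bounded. So it converges along an $\F_\alpha$-measurable random
subsequence $J_j\ge j$ (see \cite{KS}), to some $\zeta\in K_\alpha$. Then
$(Y^{J_j})$ is a link, because $K^{J_j}\subset K^j$.

\emph{Step 3: crossing one stopping time.} Let $\beta$ be simple,
$\eta\in K_\beta$, $\tau\le\beta$ a stopping time and $\delta>0$. We claim
that there are simple times $\alpha'\le\beta'\le\beta$ and a link $(Y^j)$
from some $(\alpha',\zeta)$ to $(\beta,\eta)$ such that:

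(i) with probability at least $1-\delta$, the \emph{window}
$[\alpha',\beta']$ is a neighborhood of $\tau$ in $[0,\beta]$;

(ii) $\limsup_jP(d^K_{\alpha',\beta'}(Y^j)>\eps)\le\delta$.

Let $\beta_l$ be the minimum of $\beta$ and of the first multiple of
$2^{-l}T$ which exceeds $\tau$. These simple times decrease from
$\beta_0=\beta$ to $\tau$. Starting from $\eta_0=\eta$, choose links from
$(\beta_{l+1},\eta_{l+1})$ to $(\beta_l,\eta_l)$. By (\ref{link}), each
$\psi(\eta_l-y)+c_0\beta_l$ is a bounded reverse submartingale. Hence
$\eta_l$ converges a.s.\ to an $\F_\tau$-measurable limit $\eta_\infty$. This
limit lies in $K_{\tau+}$ on $\{\tau<\beta\}$, and in $K_\tau$ on
$\{\tau=\beta\}$.

Take $\alpha_l\le\beta_l$ as at the beginning of the proof. By
(\ref{jumps}),
\[
\sup\{\dist(\eta_\infty,K_t):\ t\in\T\cap[\alpha_l,\beta_l]\}\to0
\quad\text{in probability}.
\]
Also $y_l=\E_{\alpha_l}\eta_\infty\to\eta_\infty$, since martingales are
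continuous. Take a link on $[\alpha_l,\beta_l]$ ending at $\eta_l$, and
follow it by the links already chosen. On $[\alpha_l,\beta_l]$, (\ref{E})
gives
\[
|Y^j_t-y_l|^2\le C\,\E_t\big[|Y^j_{\beta_l}-y_l|^2+\beta_l-\alpha_l\big].
\]
The expectation of the right side tends to zero when $j\to\infty$ and then
$l\to\infty$. By Doob's inequality, the claim holds with
$[\alpha',\beta']=[\alpha_l,\beta_l]$ and $l$ large.

\emph{Step 4.} Let $\eta\in K_\beta$. Choose $N$ with
$P(\tau_{N+1}\le T)\le\eps$, and put $\delta=\eps/(N+1)$. Apply Step 3 for
$i=N,N-1,\dots,0$. The first time, the terminal pair is $(\beta,\eta)$.
Afterwards it is the initial pair of the previous link. Each time, $\tau$ is
the minimum of $\tau_i$ and of the current terminal time.

Concatenating, we get a link $(Y^j)$ on $[0,\beta]$. With probability at
least $1-2\eps$, the windows cover a neighborhood in $[0,\beta]$ of every
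exceptional time. Use (ii) inside the windows and (\ref{dini}) outside. We
obtain
\[
\limsup_jP\big(d^K_{0,\beta}(Y^j)>2\eps\big)\le3\eps .
\]
Since $Y^j_\beta\to\eta$ and $\eps$ is arbitrary, $K$ is a tube.
\end{proof}

A tube is defined by a backward property. A minimal tube also has the forward
one.

\begin{proposition}\label{forward}
There is a tube $K$ with the following property. For every stopping time
$\sigma$ and every $\F_\sigma$-measurable $\eta\in K_{\sigma+}$, there are
trajectories $Y^k$ with $Y^k_\sigma=\eta$ and
$\sup_{\sigma\le t\le T}\dist(Y^k_t,K_{t+})\to0$ in probability.
\end{proposition}

\begin{proof}
Let $(t_i,y_i)$ enumerate the product of $\T$ and of a countable dense subset
of $D_0$. The bounded functional $\sum_i2^{-i}\E\,m^{y_i}_{t_i}$ increases
strictly when the tube shrinks. Choose tubes $K^{j+1}\subset K^j$ such that
$K^{j+1}$ maximizes it up to $1/j$ among the tubes contained in $K^j$. By
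Lemma \ref{inter}, $K=\bigcap_jK^j$ is a tube, and it is minimal.

For $t\in\T$ define
\[
w_t(y)=\essinf_Y\ \E_t\big[1\wedge d^K_{t,T}(Y)\big],
\]
where $Y$ runs over the trajectories with $Y_t=y$. By (\ref{gron}), $w_t$ has
a version which is Lipschitz in $y$, uniformly in $(t,\omega)$. Controls can
be pasted along countable $\F_t$-measurable partitions. So nearly optimal
controls exist from any simple time and any random starting point. Hence, for
every trajectory $Y$ and every simple $\beta$,
\[
w_t(Y_t)\le\E_t\big[1\wedge d^K_{t,\beta}(Y)+w_\beta(Y_\beta)\big]
\quad\text{on }\{t\le\beta\}.
\]
Apply this to the trajectories $Y^k$ which the definition of a tube attaches
to $(\beta,\eta)$. Let $x^k_t$ be a point of $K_t$ nearest to $Y^k_t$. By
Doob's inequality,
\begin{equation}\label{w}
\sup_{t\in\T,\ t\le\beta}\big(w_t(x^k_t)-\E_tw_\beta(\eta)\big)^+\to0
\quad\text{in probability}.
\end{equation}

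For $\eps>0$, let $K^\eps_t$ be the closure of $\{y\in K_t:w_t(y)<\eps\}$.
Since $w_T(\xi)=0$, (\ref{w}) with $\beta=T$ shows that $K^\eps_t$ is
nonempty. Let $\eta\in K_\beta$ satisfy $w_\beta(\eta)<\eps$. Then
$\sup_t\E_tw_\beta(\eta)<\eps$ a.s., because a martingale with a strictly
positive terminal value has a strictly positive infimum. By (\ref{w}), with
probability tending to one, $x^k_t\in K^\eps_t$ for all $t\le\beta$ in $\T$.
Such $\eta$ are dense among the selections of $K^\eps_\beta$, so $K^\eps$ is
a tube. By minimality $K^\eps=K$ for all $\eps$. This means that $w_t=0$ on
$K_t$.

Now let $\sigma_l\downarrow\sigma$ be simple times, with $\sigma_l>\sigma$ on
$\{\sigma<T\}$. Let $\eta_l$ be a point of $K_{\sigma_l}$ nearest to $\eta$,
so that $\eta_l\to\eta$. Start from $\eta$ with the control $0$ on
$[\sigma,\sigma_l]$. Continue with a nearly optimal control for
$w_{\sigma_l}(\eta_l)=0$. By (\ref{gron}), these trajectories have the
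required property as $l\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{main} when $\N^\circ=\{0\}$}

We correct the remaining errors by the contraction argument of Tevzadze
\cite{T}.

\begin{lemma}\label{stab}
For each $M$ there are $\delta\in(0,1)$ and $\Lambda\ge1$ with the following
property. Let $Y$ be a trajectory on $[\sigma,\tau]$ with
$\int_\sigma^\tau|Z|^2dt\le M$ a.s. To each $\F_\tau$-measurable $\zeta$ with
$\|\zeta\|_\infty\le\delta$ one can attach a trajectory $Y[\zeta]$ on
$[\sigma,\tau]$, ending at $Y_\tau+\zeta$, so that
\[
Y[0]=Y,\qquad\|Y[\zeta]-Y[\zeta']\|_\infty\le\Lambda\|\zeta-\zeta'\|_\infty .
\]
\end{lemma}

\begin{proof}
Split $[\sigma,\tau]$ into at most $1+(T+M)/\eps^2$ stochastic intervals on
which $\int(1+|Z|^2)dt\le\eps^2$. It suffices to treat one of them. The
difference $Y[\zeta]-Y$ must solve the BSDE with terminal condition $\zeta$
and generator
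\[
F(y,z)=2Q(Z,z)+Q(z)+g(t,Y+y,Z+z)-g(t,Y,Z).
\]
Use the norm $\|(y,z)\|=\|y\|_\infty+\|z\|_{\mathrm{BMO}}$. On the ball of
radius $\eps$, the Cauchy--Schwarz inequality gives
\[
\E_t\int_t|F(y,z)-F(y',z')|\,ds\le C\eps\,\|(y-y',z-z')\| .
\]
By It\^o's formula, the BSDE with terminal condition $\zeta$ and a given
driver $f_s$ has a solution of norm at most
$C(\|\zeta\|_\infty+\sup_t\|\E_t\int_t|f_s|ds\|_\infty)$. Choose $\eps$ small,
and then $\delta$ small. The Picard map is then a $\frac12$-contraction of
the ball, and its fixed point is Lipschitz in $\zeta$.
\end{proof}

Let $K$ be the tube of Proposition \ref{forward}. Put
$M=8(\max_{|y|\le2R}\psi+c_0T)$, take $\delta$ and $\Lambda$ from Lemma
\ref{stab}, and let $\eps_j=\delta(2\Lambda)^{-j}$. Start with $\sigma_0=0$
and $\eta_0\in K_{0+}$.

Suppose that $\sigma_{j-1}$ and $\eta_{j-1}\in K_{\sigma_{j-1}+}$ are given.
For a trajectory $Y^j$ starting there, let
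\[
G_j=\Big\{\sup_{t\ge\sigma_{j-1}}\dist(Y^j_t,K_{t+})\le\eps_j,\ \
\int_{\sigma_{j-1}}^T|Z^j_t|^2dt\le M\Big\}.
\]
By Proposition \ref{forward}, (\ref{E}) and Markov's inequality, we can
choose $Y^j$ bounded by $R-1$ with $P(G_j^c)\le\frac14P(\sigma_{j-1}<T)$. Put
\[
\sigma_j=\inf\{t\ge\sigma_{j-1}:\ P(G_j|\F_t)\le\tfrac12\}\wedge T .
\]
Then $P(\sigma_j<T)\le2P(G_j^c)\le\frac12P(\sigma_{j-1}<T)$. Moreover, a.s.,
\[
\dist(Y^j_{\sigma_j},K_{\sigma_j+})\le\eps_j,\qquad
\int_{\sigma_{j-1}}^{\sigma_j}|Z^j_t|^2dt\le M .
\]
This is clear on $\{\sigma_j=\sigma_{j-1}\}$. Elsewhere we have
$P(G_j|\F_{\sigma_j})\ge\frac12$, while the failure of either inequality is
an $\F_{\sigma_j}$-measurable event disjoint from $G_j$. Let $\eta_j$ be a
point of $K_{\sigma_j+}$ nearest to $Y^j_{\sigma_j}$, and continue.

It remains to close the gaps at the times $\sigma_j$. Apply Lemma \ref{stab}
to $Y^j$ on $[\sigma_{j-1},\sigma_j]$. We look for $(\zeta_j)_{j\ge1}$ such
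that
\[
\zeta_j=Y^{j+1}[\zeta_{j+1}]_{\sigma_j}-Y^j_{\sigma_j},\qquad j\ge1 .
\]
The right side has norm at most $\eps_j+\Lambda\|\zeta_{j+1}\|_\infty$. So it
maps the set of sequences with $\|\zeta_j\|_\infty\le2\eps_j$ into itself. It
is a $\frac12$-contraction for the norm $\sup_j\|\zeta_j\|_\infty/\eps_j$,
and hence has a fixed point.

Almost surely $\sigma_j=T$ for large $j$. So the pieces $Y^j[\zeta_j]$ form
one trajectory $Y$ on $[0,T]$, bounded by $R$. For large $j$ we have
$\eta_j=\xi$ and $|Y_T-\eta_j|\le3\eps_j$. Thus $Y_T=\xi$. By (\ref{E}),
$Z\in\mathrm{BMO}$. This completes the proof of Theorem \ref{main}. \qed

\section{Consequences and examples}

\subsection{Systems of two equations}

For $n=2$, only triangular systems can fail to be solvable.

\begin{corollary}\label{two}
Let $n=2$. Suppose that there is no $\nu\ne0$ for which an inequality
$|\nu\cdot Q(z)|\le C|\nu^\top z||z|$ holds. Then Equation (\ref{bsde}) has a
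solution.
\end{corollary}

\begin{proof}
If (H.1) fails, then $V=\R e$. A unit vector $\nu\perp e$ then satisfies
$\pm\nu\in\N$, and (\ref{half}) gives the excluded inequality.
\end{proof}

In the other direction, we have the following variant of the example of
\cite{FR}.

\begin{proposition}\label{no}
Let $n=2$ and $g=0$. Suppose that $|Q^1(z)|\le\frac12|z^1||z|$ and
$Q^2(z)\ge|z|^2$. Let $\xi^2=0$, and let $\xi^1$ take exactly two values,
which are consecutive zeros of $\cos(\cdot/2)$. Then no trajectory on $[0,T]$
ends at $\xi$.
\end{proposition}

\begin{proof}
Suppose that $Y_T=\xi$, and put $\Gamma_t=\exp(\frac12\int_0^t|Z|^2ds)$. The
process $\Gamma\exp(Y^2)$ is a positive local supermartingale, so
$\E\Gamma_T<\infty$. For $\varphi(y)=\cos^2(y^1/2)$ we have, with all angles
equal to $y^1/2$,
\[
\LL\varphi\ge\tfrac14(\sin^2-\cos^2)|z^1|^2-\tfrac12|\sin\cos|\,|z^1||z|
\ge-\tfrac12\varphi|z|^2 .
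\]
So $\Gamma\varphi(Y)$ is a nonnegative local submartingale, dominated by
$\Gamma_T$, with terminal value $0$. Hence $\varphi(Y)\equiv0$. By continuity
$Y^1$ is constant, whereas $\xi^1$ is not.
\end{proof}

\begin{example}
For the generator (\ref{fr}) and a unit vector $e$, the vector
$Q(e\otimes v)$ is parallel to $e$ if and only if
$\eps(e^2)^3v^1v^2=e^1|v|^2$. When $\eps\ne0$, this cannot hold for all $v$.
So (H.1) holds, and every bounded terminal condition has a solution. When
$\eps=0$, Proposition \ref{no} applies.
\end{example}

\begin{remark}
Theorem \ref{generic} is false for $d=1$. Take $n=2$ and $Q$ close to
$(0,2|z|^2)$. The cubic $z^1Q^2(z)-z^2Q^1(z)$ has a simple zero on the unit
circle near $(0,1)$. After a small rotation of the coordinates, $Q$ satisfies
the hypotheses of Proposition \ref{no}. So existence fails on an open set of
quadratic maps.
\end{remark}

\subsection{Isotropic systems}

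Condition (H.3) holds whenever $|Q^i(z)|\le C|z^i||z|$ for all $i$. Theorem
\ref{main} therefore extends the existence result of \cite{W} to all $n$ and
$d$. For large systems, however, the typical situation is the opposite one.

\begin{corollary}
Let $d\ge1$ and $Q^i(z)=\sum_{j,k}S^i_{jk}\,z^j\cdot z^k$, where
$S^1,\dots,S^n$ are independent standard Gaussian vectors in the Euclidean
space of symmetric $n\times n$ matrices. With probability tending to one as
$n\to\infty$, the map $Q$ satisfies (H.2). Equation (\ref{bsde}) then has a
solution for all $T$, $g$ and $\xi$.
\end{corollary}

\begin{proof}
For a unit vector $\nu$, compress $\sum_i\nu^iS^i$ to $\nu^\perp$. Let
$F(\nu)$ be the distance of this matrix from the negative semidefinite cone.
Then $\nu\in\N$ if and only if $F(\nu)=0$. By symmetry, the mean of
$F(\nu)^2$ is $n(n-1)/4$. Since $F(\nu)$ is a $1$-Lipschitz function of a
standard Gaussian vector, the event $F(\nu)\le1$ has probability at most
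$\exp(-cn^2)$ for large $n$.

With probability $1-O(1/n)$ we have $\sum_i|S^i|^2\le n^4$, and then $F$ is
$Cn^2$-Lipschitz in $\nu$. The sphere has a $1/(Cn^2)$-net with
$\exp(O(n\ln n))$ points. A union bound shows that $F>0$ everywhere, with
probability tending to one.
\end{proof}

\end{document}
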